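\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\rd}{\bR^d}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Dom}{Dom}

\begin{document}

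\title[Hardy's principle with Coulomb interactions]{Hardy's uncertainty principle for Schr\"odinger equations with many-body Coulomb interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hardy's uncertainty principle limits the Gaussian decay that a solution of the Schr\"odinger equation can have at two different times. For quadratic Hamiltonians, both the threshold and the extremal solutions are known. We determine them for $-\Delta+\omega^2|x|^2+V$ on $\rd$, where $\omega\ge0$ and $V$ is a many-body potential with singularities of Coulomb type. This class contains the Hamiltonians of all atoms and molecules. We prove three facts. (1) Gaussian decay in a single direction, above the threshold of the quadratic part, forces the solution to vanish, whatever the number of particles and their charges. (2) At the threshold, the solutions with Gaussian decay in all directions are exactly the multiples of the heat kernel at a complex time. (3) If a polynomial factor of degree $m$ is allowed, they form a space of dimension $\binom{m+d}{d}$, as in the free case. When $\omega>0$, (1) is proved below half a period, and (2) and (3) below a quarter of a period. Neither bound can be reached.
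\end{abstract}

\maketitle

\section{Introduction}

An uncertainty principle states that a function and its Fourier transform cannot both be concentrated. Hardy \cite{Ha} measured concentration by Gaussian decay. The propagator of a Schr\"odinger equation with a quadratic Hamiltonian is a metaplectic operator, so Hardy's theorem has a dynamical form. Cordero, Giacchi and Malinnikova \cite{CGM} proved it for all quadratic Hamiltonians, improving on Knutsen \cite{Kn}; see \cite{CGM2} for dissipative evolutions. We recall their result for
\[
H_0=-\Delta+\omega^2|x|^2,\qquad \omega\ge0 .
\]
The upper right block of the classical flow of $H_0$ is $B_tI$, where
\[
B_t=\frac{\sin 2\omega t}{\omega}.
\]
Formulas with $\omega$ in a denominator are always understood as limits when $\omega=0$. Thus $B_t=2t$ for the free particle.

\begin{theorem}[\cite{CGM}]\label{thm:free}
Let $u(t)=e^{-itH_0}u_0$, and let $M_0,M_1$ be positive-definite matrices with
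\[
|u(x,0)|\lesssim e^{-M_0x\cdot x},\qquad |u(x,T)|\lesssim e^{-M_1x\cdot x}.
\]
If $4B_T^2M_0M_1$ has an eigenvalue larger than $1$, then $u=0$. If all its eigenvalues equal $1$, then $u_0$ is a multiple of a fixed Gaussian.
\end{theorem}

The theorem has two parts: a threshold, which needs to be exceeded in one direction only, and a description of the extremizers. Escauriaza, Kenig, Ponce and Vega \cite{EKPV08,EKPV10} proved that the threshold for radial weights persists for $-\Delta+V$ when $V$ is bounded and is either small at infinity, or real and time-independent up to a rapidly decaying term. Cassano and Fanelli \cite{CF15,CF17} treated magnetic fields and harmonic oscillators with bounded perturbations. For time-dependent potentials the second part fails: there are solutions that beat the critical Gaussian by any power of $|x|$. Such examples exist with complex potentials \cite{EKPV10} and with real, compactly supported ones \cite{FS}. We refer to \cite{EKPV12,FM} for surveys.

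These results do not apply to interacting quantum particles. A Coulomb interaction is unbounded, and it does not decay along the collision planes. For the second reason it also falls outside the Lebesgue classes in which Ionescu and Kenig \cite{IK} proved uniqueness for solutions vanishing on a half-space at two times. The aim of this work is to prove both parts of Hardy's theorem for such systems.

We call $V$ a \emph{many-body potential} if it is a finite sum
\begin{equation}\label{eq:V}
V(x)=V_0(x)+\sum_{j}V_j(L_jx),\qquad V_0\in L^\infty(\rd),\quad V_j\in L^{k_j,\infty}(\bR^{k_j}),
\end{equation}
where the functions are real, $k_j\ge3$, and $L_j:\rd\to\bR^{k_j}$ is linear and onto. Throughout the paper, $V$ is a many-body potential and
\[
H=H_0+V .
\]
A \emph{solution} is a function $u(t)=e^{-itH}u_0$ with $u_0\in L^2(\rd)$.

\begin{example}\label{ex:mol}
Since $|y|^{-1}\in L^{3,\infty}(\bR^3)$, the potential of $n$ electrons in the field of nuclei placed at $P_k$,
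\[
V(x_1,\dots,x_n)=\sum_{i<j}\frac1{|x_i-x_j|}-\sum_{i,k}\frac{Z_k}{|x_i-P_k|},\qquad x_i\in\bR^3,
\]
has the form \eqref{eq:V} with $d=3n$. Moving nuclei are covered as well, after rescaling each coordinate by the square root of its mass. For $\omega>0$ the system is placed in a harmonic trap.
\end{example}

Our first result is the directional threshold.

\begin{theorem}\label{thm:dir}
Let $T>0$ with $2\omega T<\pi$, let $\mathbf e\in\rd$ be a unit vector, and let $a_0,a_1>0$. Assume that a solution $u$ satisfies
\[
e^{a_0(\mathbf e\cdot x)^2}u(\cdot,0)\in L^2(\rd),\qquad e^{a_1(\mathbf e\cdot x)^2}u(\cdot,T)\in L^2(\rd).
\]
If $4a_0a_1B_T^2>1$, then $u=0$.
\end{theorem}

Hence one coordinate of one electron in a molecule cannot be localized at two times better than that of a free particle.

The second result describes the equality case. Let $K(z,x,y)$ be the integral kernel of $e^{-zH}$, $\Re z>0$. For an integer $m\ge0$, let $\cH_m$ be the space of solutions such that
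\begin{equation}\label{eq:Hm}
|u(x,0)|\lesssim\la x\ra^me^{-a_0|x|^2},\qquad |u(x,T)|\lesssim\la x\ra^me^{-a_1|x|^2}.
\end{equation}
Define $z_0$, with $\Re z_0>0$ and $-T<\Im z_0<0$, by
\begin{equation}\label{eq:z0}
z_0=-\frac1{4\omega}\log\frac{a_0+a_1e^{4i\omega T}}{a_0+a_1+\omega}
\qquad\Big(z_0=\frac{1-4ia_1T}{4(a_0+a_1)}\ \text{ if }\omega=0\Big).
\end{equation}

\begin{theorem}\label{thm:eq}
Let $T>0$ with $4\omega T<\pi$, and let $a_0,a_1>0$ with $4a_0a_1B_T^2=1$.
\begin{itemize}
\item[$(i)$] $\cH_0$ consists of the multiples of $u(x,t)=K(z_0+it,x,0)$.
\item[$(ii)$] $\dim\cH_m=\binom{m+d}{d}$ for every $m\ge0$.
\item[$(iii)$] Let $u\ne0$ be a solution such that $\la x\ra^{-k}e^{a_0|x|^2}u(\cdot,0)$ and $\la x\ra^{-k}e^{a_1|x|^2}u(\cdot,T)$ are in $L^2(\rd)$ for some $k\ge0$. Then $u\in\cH_m$ for some $m$. For the least such $m$ and all large $r$,
\[
\int_{|x|<r}e^{2a_0|x|^2}|u(x,0)|^2dx\asymp\int_{|x|<r}e^{2a_1|x|^2}|u(x,T)|^2dx\asymp r^{2m+d}.
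\]
\end{itemize}
\end{theorem}

Thus Hardy's Gaussian is a heat kernel, and in this form it survives the interaction. In particular, the constant in Theorem \ref{thm:dir} is sharp for \emph{each} potential when $4\omega T<\pi$. Part $(iii)$ excludes $k=0$, so the endpoint examples of \cite{EKPV10,FS} have no time-independent counterpart, a question raised in \cite[Section 2]{EKPV12}. To our knowledge, no sharp form of Hardy's principle was available for Coulomb systems, and the extremizers had not been identified for any general class of potentials.

The proofs rest on the logarithmic convexity of weighted norms, which goes back to Agmon and Nirenberg \cite{AN}. From \cite{EKPV08,EKPV10} we borrow the commutator formula for Gaussian weights in real time, the regularization by the heat semigroup, and the superposition of linear weights. The description of Gaussian decay by discs in the complex time plane appears, for the free equation, in \cite[Section 2]{FM}. There are three new ingredients.
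\begin{itemize}
\item We prove convexity along curves of \emph{complex} times that enter the half-plane $\Re z<0$. In the critical case this solves the heat equation backwards until the solution collapses to a point source.
\item The weighted norms along these curves are not known to be finite in advance. We obtain their finiteness by applying the convexity inequality to all the solutions $H^ju$ at once.
\item The Coulomb singularities are absorbed by an endpoint Strichartz estimate for the skew-symmetric part of the conjugated equation, which generates metaplectic operators. The resulting constants stay bounded when the weights blow up.
\end{itemize}

\medskip
{\bf Outline.} Section \ref{sec:pre} fixes the notation and collects three preliminary estimates. Section \ref{sec:conv} contains the convexity inequality, our main tool. Theorem \ref{thm:dir} is proved in Section \ref{sec:HUP}. Theorem \ref{thm:eq} is proved in Section \ref{sec:eq}, where we also discuss the assumptions. A matrix computation and a lemma on linear evolution equations are left to the Appendices.

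\section{Notation and preliminaries}\label{sec:pre}

\subsection{The Hamiltonian}
The norm and inner product of $L^2(\rd)$ are $\|\cdot\|$ and $\la\cdot,\cdot\ra$, and $\la x\ra=(1+|x|^2)^{1/2}$. We write $q^w$ for the Weyl quantization of $q(x,\xi)$, with $\xi^w=-i\nabla$.

After a linear change of variable in $V_j$, we may assume that $L_jx$ consists of $k_j$ orthonormal coordinates. The H\"older and Sobolev inequalities in Lorentz spaces, applied in these coordinates, give
\begin{equation}\label{eq:Vb}
\|Vf\|\lesssim\|\nabla|f|\,\|+\|f\|,\qquad \|e^{s\Delta}|V|\,\|_\infty\lesssim1+s^{-1/2}.
\end{equation}
So $H$ is self-adjoint on $\Dom H_0$, and $V$ is in the Kato class. Adding a constant to $V$, we assume from now on that
\begin{equation}\label{eq:pos}
-\Delta+V\ge0 .
\end{equation}
By \cite[Sections B.6--B.7]{Si}, $e^{-sH}$ has a continuous positive kernel, and
\begin{equation}\label{eq:heat}
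K(s,x,y)\lesssim s^{-d/2}e^{-|x-y|^2/5s},\qquad 0<s\le1 .
\end{equation}
For complex $z$ we have $K(z,\cdot,0)=e^{-(z-s)H}K(s,\cdot,0)$, with any $0<s<\Re z$.

\subsection{Solutions in complex time}
A \emph{solution in complex time} is a function $W(z)=e^{-(z-z')H}f$, with $f\in L^2$ and $z'\in\bC$. It is defined by the spectral theorem for those $z$ for which $f$ lies in the domain of the operator. These $z$ form a right half-plane or the whole plane. In its interior $W$ is holomorphic, and $H^jW=(-\partial_z)^jW$ is again a solution in complex time. If $W$ vanishes at one point, it vanishes identically.

Fix an orthogonal projection $\Pi$ of $\rd$. It will have rank one in Section \ref{sec:HUP} and will be the identity in Section \ref{sec:eq}. Put $X=|\Pi x|^2$ and
\[
N(z,a)=\|e^{aX}W(z)\|,\qquad z\in\bC,\ a>0,
\]
with $N=\infty$ where $W(z)$ is not defined. A point $(z,a)$ is \emph{regular} if $N$ is bounded in a neighbourhood of it. Let $\mathcal X=\{f\in\Dom H_0:Xf\in L^2\}$, with its natural norm.

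\begin{lemma}\label{lem:reg}
If $(z,a)$ is regular, $j\ge0$ and $\lambda\in\Pi\rd$, then the map $(w,b)\mapsto e^{bX+\lambda\cdot x}H^jW(w)$ is smooth near $(z,a)$, with values in $\mathcal X$.
\end{lemma}

\begin{proof}
For some $a'>a$, the $L^2$-valued function $e^{a'X}W$ is bounded near $z$. Hence it is holomorphic, and so are the functions $e^{a'X}H^jW$. Let $\chi\in C_c^\infty(-1,1)$ be such that its integer translates sum to $1$, and let $f\in\Dom H$. By \eqref{eq:Vb} and Caccioppoli's inequality, the $\Dom H_0$ norm of $\chi(\la\Pi x\ra-k)f$ is bounded by the $L^2$ norms of $f$ and $Hf$ on $\{|\la\Pi x\ra-k|\le2\}$, uniformly in $k$. Summing over $k$ gives the claim, since $b<a'$.
\end{proof}

The next lemma is a version of the Davies--Gaffney estimate in complex time; compare \cite{CS}.

\begin{lemma}\label{lem:energy}
Let $(z(s),a(s))$, $0\le s\le1$, be a smooth curve such that
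\begin{equation}\label{eq:mono}
\alpha:=\Re z'>0,\qquad a'+\frac{4a^2|z'|^2}{\alpha}\le\omega^2\alpha .
\end{equation}
Then $N(z(1),a(1))\le N(z(0),a(0))$. In particular, for $\Re w>0$,
\begin{equation}\label{eq:fwd}
N(z+w,b)\le N(z,a)\qquad\text{if}\quad\frac1b\ge\frac1a+\frac{4|w|^2}{\Re w}.
\end{equation}
\end{lemma}

\begin{proof}
Assume that $N(z(0),a(0))<\infty$. Let $\varphi=\min(aX,k)$, $v=e^\varphi W(z(s))$ and $\beta=\Im z'$. Integrating by parts and completing a square, we find
\begin{align*}
\frac12\frac d{ds}\|v\|^2={}&\int\Big(\partial_s\varphi+\frac{|z'|^2}\alpha|\nabla\varphi|^2-\alpha\omega^2|x|^2\Big)|v|^2\\
&-\alpha\int\Big(\big|\nabla v-i\tfrac\beta\alpha v\nabla\varphi\big|^2+V|v|^2\Big).
\end{align*}
The first integral is non-positive by \eqref{eq:mono}. The second is non-negative by the diamagnetic inequality and \eqref{eq:pos}. Now let $k\to\infty$. For \eqref{eq:fwd}, use the curve $z+sw$ with $1/a(s)=1/a+4s|w|^2/\Re w$.
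\end{proof}

\subsection{A smoothing estimate for metaplectic operators}
We use the abstract Strichartz estimate of Keel and Tao \cite[Theorem 10.1]{KT} in the following case. Let $k\ge3$, and write $x=(y,w)\in\bR^k\times\bR^{d-k}$. Suppose that the operators $U(t)$, $t\in I$, are unitary on $L^2(\rd)$, and that $U(t)U(t')^*$ maps $L^1_yL^2_w$ to $L^\infty_yL^2_w$ with norm $\lesssim|t-t'|^{-k/2}$. Then
\begin{equation}\label{eq:KT}
\int_I\|U(t)f\|^2_{L^{2k/(k-2),2}_yL^2_w}\,dt\lesssim\|f\|^2 .
\end{equation}
Dispersion in the variable of one pair of particles is a classical tool in many-body scattering \cite{IO}.

\begin{lemma}\label{lem:smooth}
There are $c_0,C>0$, depending only on $d$ and $V$, with the following property. Let $|I|\le1$ and
\[
q_t=|\xi|^2+\beta(t)x\cdot\xi+\gamma(t)x\cdot x+\ell_t(x,\xi),
\]
where $\beta,\gamma$ are real matrices and $\ell_t$ is real and affine, all continuous in $t\in I$. Assume that $|I|\,|\beta|+|I|^2|\gamma|\le c_0$. If $v\in C(I;L^2)$ and $\partial_tv+iq_t^wv=h\in L^1(I;L^2)$, then
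\[
\Big(\int_I\|Vv\|^2dt\Big)^{1/2}\le C\Big(\sup_I\|v\|+\int_I\|h\|\,dt\Big).
\]
\end{lemma}

\begin{proof}
The propagator $U(t,t')$ of $q_t^w$ is a metaplectic operator composed with a phase-space translation and a phase. By Hamilton's equations, the upper right block of its symplectic matrix is $B=2(t-t')(I+O(c_0))$. For small $c_0$ this block is invertible, and the kernel of the metaplectic operator is, up to a phase,
\[
(2\pi)^{-d/2}|\det B|^{-1/2}e^{i(Q_1(x)+Q_2(x')-B^{-1}x\cdot x')}
\]
with real quadratic forms $Q_1,Q_2$; see \cite[Section 3]{CGM}. Choose orthonormal coordinates $x=(y,w)$ with $y=L_jx$, and put $k=k_j$. For fixed $y$ and $y'$, the kernel defines a rescaled Fourier transform in $w$, up to unimodular factors. Its norm is
\[
(2\pi)^{-k/2}\,|\det B\,\det(B^{-1})_{ww}|^{-1/2}\lesssim|t-t'|^{-k/2}.
\]
Phase-space translations preserve the mixed norms, so \eqref{eq:KT} applies. H\"older's inequality then gives $\int_I\|V_j(L_jx)U(t,t')f\|^2dt\lesssim\|f\|^2$. The same bound is trivial for $V_0$. Duhamel's formula and Minkowski's inequality conclude the proof.
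\end{proof}

\section{A convexity inequality in complex time}\label{sec:conv}

\subsection{The frequency function}
Let $W\ne0$, and let $(z(t),a(t))$ be a smooth curve of regular points. We assume that $\Re z$ is constant unless $\Pi=I$. For $\lambda\in\Pi\rd$ put $\varphi=aX+\lambda\cdot x$ and $v=e^\varphi W(z)$. Then
\[
\dot v=(S+A)v-\dot zVv,
\]
where $S$ and $A$ are the symmetric and skew-symmetric parts of the operator with Weyl symbol
\begin{equation}\label{eq:symbol}
\dot aX-\dot z\big(|\xi|^2-|\nabla\varphi|^2+\omega^2|x|^2+2i\nabla\varphi\cdot\xi\big).
\end{equation}
Given a smooth function $\mu(t)>0$, we set
\begin{gather*}
\cC=\partial_t(\mu S)+\mu[S,A],\qquad \hat v=v/\|v\|,\qquad \nu=\la S\hat v,\hat v\ra,\\
E=\|(S-\nu)\hat v\|,\qquad F=|\dot z|\,\|V\hat v\|.
\end{gather*}
With $f=-\dot zV\hat v$, we have $\frac d{dt}\log\|v\|=\nu+\Re\la f,\hat v\ra$ and
\[
\partial_t\hat v=A\hat v+(S-\nu)\hat v+\big(f-\Re\la f,\hat v\ra\hat v\big).
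\]
Therefore
\begin{equation}\label{eq:first}
\Big|\frac d{dt}\log\|v\|-\nu\Big|\le F,\qquad\|\partial_t\hat v-A\hat v\|\le E+F .
\end{equation}
Moreover $\dot\nu=\la(\dot S+[S,A])\hat v,\hat v\ra+2E^2+2\Re\la(S-\nu)\hat v,f\ra$, and so
\begin{equation}\label{eq:second}
\frac d{dt}(\mu\nu)\ge\la\cC\hat v,\hat v\ra+\mu(E^2-F^2).
\end{equation}
These computations are justified by Lemma \ref{lem:reg} and the density of Schwartz functions in $\mathcal X$.

\subsection{The inequality}
By a \emph{path} we mean a curve as above, not necessarily made of regular points, of the form
\[
\Gamma(t)=(\sigma(t)+it,\,a(t)),\qquad t_0\le t\le t_1,
\]
together with a function $\mu$. The parameter $\eps$ below allows the weight to blow up at one time.

\begin{proposition}\label{prop:carl}
Let $\Gamma$ be a path of regular points. Let $M\ge1$, $0<\eps\le1$ and $\rho(t)=|t-t_*|+\eps$. Assume that $t_*-t_0$ and $t_1-t_*$ belong to $[M^{-1},M]$, and that
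\[
|\dot\sigma|\le M,\qquad a\le M/\rho,\qquad M^{-1}\le\mu/\rho^2\le M,\qquad \cC\ge-\Theta
\]
for some constant $\Theta\ge0$. Then
\[
\|v(t_*)\|\le e^{C(1+\Theta/\eps)}\max\big(\|v(t_0)\|,\|v(t_1)\|\big),
\]
where $C$ depends only on $M$, $d$, $\omega$ and $V$.
\end{proposition}

\begin{proof}
Let $g$ solve $-(\mu g')'=\delta_{t_*}$ with $g(t_0)=g(t_1)=0$. Then $\mu g'=\vartheta_0$ on $(t_0,t_*)$ and $\mu g'=-\vartheta_1$ on $(t_*,t_1)$, where $\vartheta_0+\vartheta_1=1$. The integrals of $1/\mu$ over these two intervals are both comparable to $1/\eps$, so $\vartheta_0\asymp\vartheta_1\asymp1$. For $t<t_*$ we have $\int_{t_0}^t\rho^{-2}=(t-t_0)/(\rho(t)\rho(t_0))$, and similarly for $t>t_*$. It follows that $g\lesssim1/\eps$ and
\[
\mu g\asymp\delta(t):=\min\big(\rho(t),\,t-t_0,\,t_1-t\big).
\]
Multiply the derivative of $\log\|v\|$ by $\mu g'$ and integrate. By \eqref{eq:first} and \eqref{eq:second},
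\begin{multline}\label{eq:green}
\log\|v(t_*)\|-\vartheta_0\log\|v(t_0)\|-\vartheta_1\log\|v(t_1)\|\\
\le\Theta\int g+\int\big(\mu g\,(F^2-E^2)+F\big).
\end{multline}
We have to bound the last integral.

Let $c>0$ be small. Since $\delta$ is $1$-Lipschitz, we can partition $(t_0,t_1)$ into intervals $I$ on which $c\delta/4\le|I|\le c\delta$. By \eqref{eq:symbol}, $A=-iq^w$ with
\[
q=|\xi|^2+2\dot\sigma\,\nabla\varphi\cdot\xi-|\nabla\varphi|^2+\omega^2|x|^2,\qquad\nabla\varphi=2a\Pi x+\lambda .
\]
As $a|I|\le cM$, Lemma \ref{lem:smooth} applies on each $I$ if $c$ is small. Note that $\lambda$ enters only the affine part of $q$. Applying the lemma to $\hat v$ and using \eqref{eq:first}, we get
\[
\int_IF^2\le C+C|I|\int_I(E^2+F^2).
\]
For small $c$ the term $F^2$ on the right is absorbed, and
\[
\int_IF^2\le C+C|I|\int_IE^2 .
\]
Let $\delta_I=\inf_I\mu g$, which is comparable to $\sup_I\mu g$ and to $|I|/c$. Then
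\begin{align*}
\int_I(\mu gF^2+F)&\le C\delta_I+C\delta_I|I|\int_IE^2+C|I|^{1/2}+C|I|\Big(\int_IE^2\Big)^{1/2}\\
&\le\delta_I\int_IE^2+C\big(\delta_I+|I|^{1/2}+|I|^2/\delta_I\big),
\end{align*}
provided $c$ is small enough. We now fix $c$. The contribution of $I$ to the last integral in \eqref{eq:green} is at most $C|I|^{1/2}$. Finally, $\sum_I|I|^{1/2}\lesssim\int\delta^{-1/2}dt\le C$, uniformly in $\eps$.
\end{proof}

\subsection{Propagation of regular points}
Proposition \ref{prop:carl} assumes that the norms along the path are finite. This is a real issue, since formal convexity arguments can lead to false conclusions \cite[Section 6]{EKPV08}. The next result removes the assumption.

The symbol of $\cC$ is a quadratic form in $(\Pi x,\Pi\xi,\lambda)$. We say that a path is \emph{strictly convex} if, for $\lambda=0$ and all $t$, this form is positive-definite in $(\Pi x,\Pi\xi)$.

\begin{proposition}\label{prop:cont}
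Let $\Gamma_\tau$ be a smooth family of strictly convex paths on $[t_0,t_1]$, with $\tau$ in an interval. Assume that the endpoints of every $\Gamma_\tau$ are regular. If one of the paths consists of regular points, then all of them do.
\end{proposition}

\begin{proof}
We may restrict $\tau$ to a compact interval. All constants below are uniform on it. By compactness there is $\delta>0$ such that
\begin{equation}\label{eq:ends}
N(z+w,a+\delta)\le C\qquad\text{for }|w|\le\delta,
\end{equation}
whenever $(z,a)=\Gamma_\tau(t)$ and $t$ is within distance $\delta$ of $t_0$ or $t_1$. By Cauchy's inequalities, at the endpoints we have
\[
\|e^{aX+\lambda\cdot x}H^jW(z)\|\le Cj!\,\delta^{-j}e^{|\lambda|^2/4\delta},\qquad j\ge0,\ \lambda\in\Pi\rd .
\]
By strict convexity, the symbol of $\cC$ is at least $-C|\lambda|^2$. A non-negative quadratic polynomial is a sum of squares of real affine functions, so $\cC\ge-C|\lambda|^2$ as an operator.

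Suppose that $\Gamma_\tau$ consists of regular points. They are also regular for $H^jW$. Apply Proposition \ref{prop:carl} to $H^jW$, with $\eps=1$ and any $t_*\in[t_0+\delta,t_1-\delta]$. At $(z,a)=\Gamma_\tau(t_*)$ we obtain
\[
\|e^{aX+\lambda\cdot x}H^jW(z)\|^2\le C(j!\,\delta^{-j})^2e^{C_1|\lambda|^2},
\]
with constants independent of $j$ and $\lambda$. Multiply by $e^{-(C_1+1)|\lambda|^2}$ and integrate over $\lambda\in\Pi\rd$. With $\delta'=1/(2C_1+2)$, this gives
\[
\|e^{(a+\delta')X}H^jW(z)\|\le Cj!\,\delta^{-j}.
\]
Hence, for $|w|\le\delta/2$, the series $\sum_j(-w)^jH^jW(z)/j!$ converges in the weighted norm. By the spectral theorem its sum is $W(z+w)$. Thus $N(z+w,a+\delta')\le C$.

Together with \eqref{eq:ends}, this shows that a neighbourhood of $\Gamma_\tau$ consists of regular points, and that its size does not depend on $\tau$. So we can pass from $\tau$ to all parameters within a fixed distance of $\tau$. Finitely many steps cover the interval.
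\end{proof}

\section{The uncertainty principle}\label{sec:HUP}

\subsection{Proof of Theorem \ref{thm:dir}}
Rotate so that $\mathbf e\cdot x=x_1$, and take $X=x_1^2$ and $W(z)=e^{-zH}u_0$. Suppose that $u_0\neq0$. Fix $\kappa>1$ such that
\[
\kappa':=\frac{\kappa}{2B_T\sqrt{a_0a_1}}<1 .
\]
By \eqref{eq:fwd} we can fix $\sigma>0$ so small that $(\sigma,\kappa'a_0)$ and $(\sigma+iT,\kappa'a_1)$ are regular.

\smallskip
\noindent\textbf{The paths.} For $0<\psi<\pi$ and $0\le t\le T$, let
\[
y(t)=\frac{B_{T-t}\,a_0^{-1/2}+B_t\,a_1^{-1/2}e^{i\psi}}{B_T}.
\]
Then $\ddot y=-4\omega^2y$, and $\mathsf w=\Im(\bar y\dot y)=2\sin\psi/(B_T\sqrt{a_0a_1})$ is a positive constant. Hence $y\ne0$ and $\frac{d^2}{dt^2}|y|=-4\omega^2|y|+\mathsf w^2|y|^{-3}$. Define
\[
\Gamma_\psi(t)=(\sigma+it,\,a(t)),\qquad a=\frac{\kappa\mathsf w}{4|y|^2},\qquad\mu=|y|^2 .
\]
We have $a(0)=\kappa'a_0\sin\psi$ and $a(T)=\kappa'a_1\sin\psi$. So the endpoints are regular, and $N$ is bounded there uniformly in $\psi$.

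For $\lambda=0$, the symbols of $S$ and $iA$ are $\dot ax_1^2+4ax_1\xi_1$ and $|\xi|^2+\omega^2|x|^2-4a^2x_1^2$. The function $\mu$ is a positive constant times $1/a$. Up to this constant, the symbol of $\cC$ is
\[
8\Big(\xi_1+\frac{\dot a}{4a}x_1\Big)^2+\Big(\frac{\ddot a}a-\frac{3\dot a^2}{2a^2}+32a^2-8\omega^2\Big)x_1^2 .
\]
Now
\[
\frac{\ddot a}a-\frac{3\dot a^2}{2a^2}=-\frac2{|y|}\frac{d^2|y|}{dt^2}=8\omega^2-\frac{32a^2}{\kappa^2}.
\]
So the coefficient in the second bracket is $32a^2(1-\kappa^{-2})>0$, and the paths are strictly convex.

\smallskip
\noindent\textbf{Regularity.} Since $2\omega T<\pi$, we have $B_t>0$ on $(0,T]$. Hence $|y|$ is bounded below for small $\psi$, and $a\to0$ uniformly as $\psi\to0$. By \eqref{eq:fwd}, $\Gamma_\psi$ consists of regular points when $\psi$ is small. By Proposition \ref{prop:cont}, this holds for every $\psi\in(0,\pi)$.

\smallskip
\noindent\textbf{The limit $\psi\to\pi$.} We have
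\[
B_T^2|y|^2=\big(B_{T-t}a_0^{-1/2}-B_ta_1^{-1/2}\big)^2+\frac{2(1+\cos\psi)B_tB_{T-t}}{\sqrt{a_0a_1}} .
\]
The derivative of $B_t/B_{T-t}$ is $2B_T/B_{T-t}^2>0$. So the first bracket has exactly one zero $t_*$ in $[0,T]$, and this zero is simple and interior. With $\eps=\pi-\psi\le1$ and $\rho=|t-t_*|+\eps$, we get
\[
|y|\asymp\rho,\qquad a\asymp\eps/\rho^2\le1/\rho .
\]
Proposition \ref{prop:carl} applies with $\lambda=0$, $\Theta=0$ and a constant $M$ independent of $\eps$. It gives
\[
\|e^{a(t_*)x_1^2}W(\sigma+it_*)\|\le C,\qquad a(t_*)\asymp1/\eps .
\]
Letting $\eps\to0$, we find $W(\sigma+it_*)=0$. Hence $u_0=0$, a contradiction. \qed

\subsection{Examples}
Let $T>0$ with $2\omega T<\pi$. For commuting matrices we recover the eigenvalue criterion of Theorem \ref{thm:free}, with no non-degeneracy assumption.

\begin{corollary}
Let $M_0,M_1$ be commuting positive-semidefinite matrices. Let $u$ be a solution such that $e^{M_0x\cdot x}u(\cdot,0)$ and $e^{M_1x\cdot x}u(\cdot,T)$ are in $L^2(\rd)$. If $4B_T^2M_0M_1$ has an eigenvalue larger than $1$, then $u=0$.
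\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:dir} to a suitable common eigenvector.
\end{proof}

In Example \ref{ex:mol}, the hypothesis of Theorem \ref{thm:dir} involves only the one-particle density
\[
\varrho(y,t)=\int|u(y,x_2,\dots,x_n,t)|^2\,dx_2\cdots dx_n,\qquad y\in\bR^3 .
\]

\begin{corollary}
If $u\ne0$ and the functions $e^{2a_0y_1^2}\varrho(y,0)$ and $e^{2a_1y_1^2}\varrho(y,T)$ are integrable on $\bR^3$, with $a_0,a_1>0$, then $4a_0a_1B_T^2\le1$.
\end{corollary}

\section{The equality case}\label{sec:eq}

In this section $\Pi=I$ and $X=|x|^2$. Let $\Sigma=\{z\in\bC:4\omega|\Im z|<\pi\}$. For $\Re z>0$, Mehler's formula for the kernel $K_0$ of $e^{-zH_0}$ gives
\[
K_0(z,x,0)=(2\pi p(z))^{-d/2}e^{-\frac\omega2\coth(2\omega z)|x|^2},\qquad p(z)=\frac{\sinh2\omega z}\omega .
\]
We denote its decay rate by $\fa(z)=\frac\omega2\Re\coth2\omega z$.

\subsection{Weights as discs}
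To $(z,a)\in\Sigma\times(0,\infty)$ we attach the closed disc $\cD(z,a)\subset\bC$ whose radius $R$ and centre $c$ are given by
\begin{equation}\label{eq:disc}
R=\frac{e^{4\omega\Re z}}{4(\omega+2a)},\qquad 1-4\omega c=\frac{2a}{\omega+2a}\,e^{4\omega z}.
\end{equation}
For $\omega=0$ this means $R=1/8a$ and $c=R-z$. Let $\Omega=\{c\in\bC:1-4\omega c\notin(-\infty,0]\}$, which is star-shaped about $0$. The map $(z,a)\mapsto(c,R)$ is a diffeomorphism onto $\Omega\times(0,\infty)$, with inverse
\begin{equation}\label{eq:inv}
a=\frac{|1-4\omega c|}{8R},\qquad4\omega z=\log\big(4\omega R+|1-4\omega c|\big)+i\arg(1-4\omega c).
\end{equation}
We may thus write $N(\cD)$ and speak of regular discs. The following lemma is proved in Appendix \ref{app:A}.

\begin{lemma}\label{lem:alg}
Consider a smooth curve of discs $(c(s),R(s))$, and take $\lambda=0$.
\begin{itemize}
\item[$(i)$] If $|c'|<R'$, then \eqref{eq:mono} holds.
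\item[$(ii)$] Let $c$ be affine in $s$, and let the dot stand for $R^2\partial_s$. Then
\[
\dot S+[S,A]=\tfrac12\big(2|c'|^2-(R^2)''\big)R^3e^{-4\omega\Re z}\big(-\Delta+(\omega+2a)^2|x|^2\big).
\]
\item[$(iii)$] If $\Re z>0$, then $R^2-|c|^2=2R\,|p(z)|^2(\fa(z)-a)$.
\end{itemize}
\end{lemma}

Suppose that $\cD$ lies in the interior of $\cD'$, and that the segment between their centres lies in $\Omega$. Interpolating $c$ and $R$ linearly, we get from $(i)$ and Lemma \ref{lem:energy} that
\begin{equation}\label{eq:incl}
N(\cD')\le N(\cD).
\end{equation}
In particular, $\cD'$ is regular if $N(\cD)<\infty$.

\subsection{Solutions with a point source}
Let $\bD_R$ be the disc with centre $0$ and radius $R$. It corresponds to $a=1/8R$ and to the real time $z=\frac1{4\omega}\log(1+4\omega R)$. Put $\lambda_m=m/2+d/4$. Let $\cE_m$ be the space of solutions in complex time such that
\[
N(\bD_R)=O(R^{-\lambda_m})\qquad\text{as }R\to0,
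\]
and let $\cE_{-1}=\{0\}$. These solutions are defined for all $\Re z>0$. By \eqref{eq:incl}, every disc that contains $0$ in its interior is regular for them.

\begin{proposition}\label{prop:dim}
We have $\dim\cE_m=\binom{m+d}d$, and $\cE_0$ is spanned by $K(z,\cdot,0)$. If $W\in\cE_m\setminus\cE_{m-1}$, then $N(\bD_R)\asymp R^{-\lambda_m}$ as $R\to0$.
\end{proposition}

\begin{proof}
Parametrize the discs $\bD_R$ by $\tau=\log R\le0$, and put $\kappa=\omega+2a$. Then $\dot a=-a$ and $\dot z=1/4\kappa$, and \eqref{eq:symbol} gives
\[
S+A=-\frac1{4\kappa}\big(-\Delta+\kappa^2|x|^2\big)-\frac a\kappa\Big(x\cdot\nabla+\frac d2\Big).
\]
Define $w$ by $e^{a|x|^2}W(z,x)=\kappa^{d/4}w(\tau,\sqrt\kappa\,x)$. Then $\|w(\tau)\|=N(\bD_R)$ and
\begin{equation}\label{eq:anc}
\dot w=-\cL w+\cB(\tau)w,\qquad\cL=\tfrac14(-\Delta+|y|^2),\quad\cB(\tau)=-\frac{V(y/\sqrt\kappa)}{4\kappa}.
\end{equation}
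By \eqref{eq:Vb} and duality, $\|\cL^{-1/2}\cB(\tau)\|\lesssim\kappa^{-1/2}\lesssim e^{\tau/2}$.

Conversely, let $w$ be a mild solution of \eqref{eq:anc} on $(-\infty,0]$, and fix $\tau'<0$. Let $W$ be the solution in complex time that corresponds to $w(\tau')$ at $\tau'$. By \eqref{eq:incl}, it yields a bounded classical solution of \eqref{eq:anc} for $\tau>\tau'$, which tends weakly to $w(\tau')$ as $\tau\downarrow\tau'$. By uniqueness of mild solutions, this is $w$. So $W$ does not depend on $\tau'$, and the correspondence is one-to-one.

The dimension and the two-sided bound now follow from Lemma \ref{lem:lev}. By \eqref{eq:heat}, the non-zero solution $K(z,\cdot,0)$ belongs to $\cE_0$.
\end{proof}

We next show that these solutions have exactly the decay of the unperturbed ones.

\begin{proposition}\label{prop:up}
If $W\in\cE_m$, $z\in\Sigma$ and $\Re z>0$, then $|W(z,x)|\lesssim\la x\ra^me^{-\fa(z)|x|^2}$.
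\end{proposition}

\begin{proof}
The function $p$ maps $\Sigma\cap\{\Re z>0\}$ conformally onto the right half-plane. Define $z_s$, $0<s\le1$, by $p(z_s)=s\,p(z)$. The derivative $z_s'=\tanh(2\omega z_s)/(2\omega s)$ is continuous and has positive real part on the closed interval $[0,1]$. Hence $\fa(z_s)\asymp1/s$. Put
\[
G(s,\eta)=\frac{W(z_s,s\eta)}{K_0(z_s,s\eta,0)} .
\]
A direct computation gives
\[
\partial_sG=z_s'\big(s^{-2}\Delta G-V(s\eta)G\big).
\]
By Lemma \ref{lem:alg}$(iii)$, the point $(z_s,a)$ is regular for every $a<\fa(z_s)$. So $e^{-\delta|\eta|^2}G$ is continuous in $H^2$ and $C^1$ in $L^2$ for every $\delta>0$, and Duhamel's formula is valid for this equation.

Without the potential, the propagator from $s_1$ to $s_2$ is the heat kernel at the complex time $\int_{s_1}^{s_2}z_s's^{-2}ds$. The real part and the modulus of this time are comparable to $1/s_1-1/s_2$. So, for suitable constants $C_1$ and $M$, its kernel is dominated by that of $C_1\mathsf P(s_2,s_1)$, where
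\[
\mathsf P(s_2,s_1)=e^{M(1/s_1-1/s_2)\Delta}.
\]
Let $s_1<s<s_2$. The product of the kernels of $\mathsf P(s_2,s)$ and $\mathsf P(s,s_1)$ is the kernel of $\mathsf P(s_2,s_1)$ times a heat kernel in the middle variable. The time $t$ of the latter satisfies
\[
\frac M{s^2t}=\frac1{s_2-s}+\frac1{s-s_1}.
\]
Therefore \eqref{eq:Vb} gives the inequality between kernels
\[
\int_{s_1}^{s_2}\mathsf P(s_2,s)\,|V(s\,\cdot)|\,\mathsf P(s,s_1)\,ds\le C\sqrt{s_2-s_1}\;\mathsf P(s_2,s_1).
\]
If $s_2-s_1$ is below a fixed constant, iterating Duhamel's formula produces a geometric series. The remainder tends to zero, because $\int_{s_1}^{s_2}\mathsf P(s_2,s)|V(s\,\cdot)G(s)|\,ds$ is finite almost everywhere. We obtain $|G(s_2)|\le2C_1\mathsf P(s_2,s_1)|G(s_1)|$. After a bounded number of such steps,
\[
|G(1)|\le C\,\mathsf P(1,s)|G(s)|\quad\text{a.e.},
\]
with $C$ independent of $s$.

Given $x$, choose a dyadic $s\le1/2$ with $s\asymp\la x\ra^{-2}$. The kernel of $\mathsf P(1,s)$ at $(x,\eta)$ is at most $Cs^{d/2}e^{-2\delta s|\eta|^2}$, for a constant $\delta>0$ that we take so small that $2\delta/s\le\fa(z_s)$. Thus
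\[
|G(1,x)|\lesssim\int e^{(\fa(z_s)-2\delta/s)|y|^2}|W(z_s,y)|\,dy\lesssim s^{d/4}N\big(z_s,\fa(z_s)-\delta/s\big).
\]
By Lemma \ref{lem:alg}$(iii)$, the last disc contains $\bD_R$ with $R=\delta s|p(z)|^2$. By \eqref{eq:incl},
\[
|G(1,x)|\lesssim s^{d/4-\lambda_m}\asymp\la x\ra^m .\qedhere
\]
\end{proof}

The lower bound uses a frequency argument in the spirit of Poon \cite{Po}.

\begin{proposition}\label{prop:low}
Let $W\in\cE_m\setminus\cE_{m-1}$ and $z\in\Sigma$, with $\Re z>0$ and $\Im z\ne0$. Then
\[
N(z,\fa(z)-\eps)\gtrsim\eps^{-\lambda_m}\qquad\text{for small }\eps>0 .
\]
\end{proposition}

\begin{proof}
All constants are independent of $\eps$. Let $c$ and $R_1$ be the centre and the radius of $\cD(z,\fa(z)-\eps)$. Then $|\Im c|\asymp1$, and $\eta:=R_1^2-|c|^2\asymp\eps$ by Lemma \ref{lem:alg}$(iii)$. For $0<s\le1$, let $\cD_s$ have centre $sc$ and radius
\[
R=\sqrt{s\eta+s^2|c|^2},
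\]
and let $z(s)$ be the corresponding time. These discs contain $0$ in their interior, so they are regular. Since $sc=o(R)$ as $s\to0$, Proposition \ref{prop:dim} and \eqref{eq:incl} give
\begin{equation}\label{eq:small}
N(\cD_s)\asymp(s\eta)^{-\lambda_m/2}\qquad\text{for }s\ll\eta .
\end{equation}

We have $R'>|c|$ and $RR'\asymp s+\eta$. With $\zeta=1-4\omega sc$, formula \eqref{eq:inv} gives $|z'|\lesssim R'$ and
\[
\Re z'=\frac{R'-\Re(c\bar\zeta)/|\zeta|}{4\omega R+|\zeta|}\asymp R',
\]
because $\Im(c\bar\zeta)=\Im c$. Let the dot stand for $R^2\partial_s$, and take $\mu=1$ and $\lambda=0$. Then
\[
\alpha:=\Re\dot z\asymp|\dot z|\asymp R^2R'\asymp R(s+\eta).
\]
By Lemma \ref{lem:alg}$(ii)$, $\cC=0$. By \eqref{eq:symbol} and Lemma \ref{lem:alg}$(i)$, the symbol of $S$ is at most $-\alpha|\xi-2a\alpha^{-1}(\Im\dot z)x|^2$, and the difference is a function of $x$ alone. The diamagnetic inequality and \eqref{eq:Vb} then yield
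\[
n:=-\nu\ge\alpha\|\nabla|\hat v|\,\|^2,\qquad F\lesssim\alpha+\sqrt{\alpha n}.
\]
In terms of $s$, the inequalities \eqref{eq:first} and \eqref{eq:second} read
\begin{equation}\label{eq:ode}
\Big|\frac d{ds}\log N(\cD_s)+\frac n{R^2}\Big|\le\frac F{R^2},\qquad n'\le\frac{F^2}{R^2}\lesssim R'(n+\alpha).
\end{equation}

For each $\delta>0$ we have $F\le\delta n+C_\delta\alpha$. Hence $\frac d{ds}\log N(\cD_s)\le-(1-\delta)n/R^2+C_\delta R'$. Since $R^2\sim s\eta$ as $s\to0$, the upper bound in \eqref{eq:small} forces
\[
\liminf_{s\to0}n\le\lambda_m\eta/2 .
\]
The function $R(s+\eta)$ is increasing and dominates $\eta R$. So Gronwall's lemma and \eqref{eq:ode} give $n\le\lambda_m\eta/2+C\alpha$ on $(0,1]$. In particular $n\lesssim s+\eta$ and $F/R^2\lesssim R^{-1/2}R'$. Therefore
\[
\frac d{ds}\log N(\cD_s)\ge-\frac{\lambda_m\eta}{2R^2}-CR^{-1/2}R' .
\]
The last term has a bounded integral, and $\log\frac s{\eta+s|c|^2}$ is a primitive of $\eta/R^2$. Integrating from $s\ll\eta$ to $1$ and using \eqref{eq:small}, we conclude that
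\[
\log N(\cD_1)\ge-\frac{\lambda_m}2\log(s\eta)+\frac{\lambda_m}2\log\frac s\eta-C=-\lambda_m\log\eta-C .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:eq}}
Let $z_1=z_0+iT$. Both $z_0$ and $z_1$ lie in $\Sigma$ and are not real. Let $c_j$ and $R_j$ be the centre and the radius of $\cD(z_j,a_j)$. From \eqref{eq:z0} and \eqref{eq:disc} we get
\[
\frac{c_0}{R_0}+\frac{c_1}{R_1}=0,\qquad|c_0-c_1|^2-(R_0+R_1)^2=4R_0R_1\big(4a_0a_1B_T^2-1\big)=0 .
\]
So the two discs are externally tangent at the origin. In particular $|c_j|=R_j$, and Lemma \ref{lem:alg}$(iii)$ gives
\begin{equation}\label{eq:rates}
\fa(z_0)=a_0,\qquad\fa(z_1)=a_1 .
\end{equation}
To a solution $u$ we associate $W(z)=e^{-(z-z_0)H}u_0$, so that $u(t)=W(z_0+it)$.

\smallskip
\noindent\textbf{Collapse to a point source.} Let $u$ be as in $(iii)$. Then $N(z_j,a_j-\eps)\lesssim\eps^{-k/2}$ for small $\eps$. For $\tau>0$, consider the curve $\Gamma_\tau$ of discs
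\[
c(s)=(1-s)c_0+sc_1,\qquad R(s)^2=|c(s)|^2+\tau(2-s^2),\qquad0\le s\le1 .
\]
The centres lie in $\Omega$, and $c(s_*)=0$ for one $s_*\in(0,1)$. By \eqref{eq:inv}, $t=\Im z$ depends only on $s$, and $dt/ds\asymp1$ because $0<4\omega T<\pi$ or $\omega=0$. So $\Gamma_\tau$ is a path on $[\Im z_0,\Im z_1]$. We take $\mu=R^2\,dt/ds$. Then $\mu\,\cC$ is the operator in Lemma \ref{lem:alg}$(ii)$, and $2|c'|^2-(R^2)''=2\tau$. Thus the paths are strictly convex.

For $\tau\le1$ and a small constant $\delta>0$, the end discs of $\Gamma_\tau$ contain the discs $\cD(z_j,a_j-\delta\tau)$ in their interior. By \eqref{eq:incl}, the end discs are regular for every $\tau>0$, and their norms are $O(\tau^{-k/2})$ as $\tau\to0$. For large $\tau$, every disc of $\Gamma_\tau$ contains an end disc of $\Gamma_1$ in its interior, and hence is regular. By Proposition \ref{prop:cont}, all the discs of all the paths are regular.

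Now let $\tau\le1$, $\eps=\sqrt\tau$ and $t_*=t(s_*)$. Then $R\asymp|t-t_*|+\eps$ and $|R'|\lesssim1$. By \eqref{eq:inv}, the hypotheses of Proposition \ref{prop:carl} hold with $\lambda=0$, $\Theta=0$ and a constant $M$ independent of $\tau$. The disc at $t_*$ is $\bD_R$ with $R^2=\tau(2-s_*^2)$. We obtain
\[
N(\bD_R)\lesssim R^{-k}\qquad\text{as }R\to0 .
\]
Hence $W\in\cE_m\setminus\cE_{m-1}$ for some $m\ge0$.

\smallskip
\noindent\textbf{Conclusion.} By Proposition \ref{prop:up} and \eqref{eq:rates}, every element of $\cE_m$ defines a solution in $\cH_m$. Let $W\in\cE_m\setminus\cE_{m-1}$ and $\phi_j=e^{a_j|x|^2}W(z_j)$. Propositions \ref{prop:up} and \ref{prop:low} give
\[
|\phi_j|\lesssim\la x\ra^m,\qquad\int e^{-2\eps|x|^2}|\phi_j|^2dx\gtrsim\eps^{-m-d/2}.
\]
By the first bound, the region $|x|>M\eps^{-1/2}$ accounts for less than half of the lower bound if $M$ is large. Hence $\int_{|x|<r}|\phi_j|^2\asymp r^{2m+d}$ for large $r$. In particular, $u$ does not belong to $\cH_{m'}$ for any $m'<m$. This proves $(iii)$.

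Every non-zero element of $\cH_m$ satisfies the hypothesis of $(iii)$. So the map $u\mapsto W$ identifies $\cH_m$ with $\cE_m$. Parts $(i)$ and $(ii)$ follow from Proposition \ref{prop:dim}. \qed

\subsection{Considerations about the assumptions}

\begin{remark}[The threshold]
Let $4\omega T<\pi$ and $4a_0a_1B_T^2<1$. Choose a critical pair $a_0'>a_0$, $a_1'>a_1$. All its spaces $\cH_m$ consist of solutions that satisfy the decay conditions of Theorem \ref{thm:dir}. So, for every $V$, these solutions form a space of infinite dimension.
\end{remark}

\begin{remark}[The length of the time interval]
Let $\omega>0$. If $2\omega T=\pi$ and $V=0$, the propagator preserves compact supports, and no Gaussian rates force a solution to vanish.

Theorem \ref{thm:eq} fails at $4\omega T=\pi$. To see this, we use the profile of \cite{EKPV10,FS}. Let $\phi=\la x\ra^{-k}e^{-\omega|x|^2/2}$ with $k>d/2$, and put $V=\Delta\phi/\phi-\omega^2|x|^2$. This potential is real, smooth and bounded, and $H\phi=0$. The pair $a_0=a_1=\omega/2$ is critical, and $e^{\omega|x|^2/2}\phi\in L^2$. So the stationary solution $\phi$ violates $(iii)$.
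\end{remark}

\begin{remark}[Identical particles]
The isomorphism in Lemma \ref{lem:lev} commutes with the orthogonal maps that preserve $V$. Hence the group of these maps acts on $\cH_m$ as it does on polynomials of degree at most $m$. In Example \ref{ex:mol}, $\cH_m$ contains a non-zero antisymmetric solution exactly when there is a non-zero antisymmetric polynomial in $x_1,\dots,x_n$ of degree at most $m$.
\end{remark}

We do not treat non-commuting matrices $M_0,M_1$. We also leave open the equality case for non-radial weights, and for $\pi<4\omega T<2\pi$.

\appendix

\section{Proof of Lemma \ref{lem:alg}}\label{app:A}

Let $P=-\Delta$, $X=|x|^2$ and $\Lambda=x\cdot\nabla+d/2$. Then $[P,X]=-4\Lambda$, $[\Lambda,X]=2X$ and $[\Lambda,P]=-2P$. So
\[
\mathsf m(\alpha P+\beta\Lambda+\gamma X)=\begin{pmatrix}-\beta&-2\alpha\\-2\gamma&\beta\end{pmatrix}
\]
is an isomorphism of Lie algebras onto $\mathfrak{sl}(2,\bC)$. With $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ we have $\mathsf m(G)^*J=J\mathsf m(G^*)$. Define
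\[
g=e^{a\mathsf m(X)}e^{-z\mathsf m(H_0)},\qquad h=g^*Jg .
\]

Let $Y_\zeta=(2\zeta,\,1-2\omega\zeta)^T$ for $\zeta\in\bC$. Then $e^{-z\mathsf m(H_0)}Y_\zeta=e^{2\omega z}Y_{\zeta'}$, where $1-4\omega\zeta'=e^{-4\omega z}(1-4\omega\zeta)$, and $\zeta'=\zeta+z$ if $\omega=0$. Therefore
\begin{equation}\label{eq:form}
Y_\zeta^*hY_\zeta=e^{4\omega\Re z}\big(4\Re\zeta'-8(\omega+2a)|\zeta'|^2\big)=\frac2R\big(R^2-|\zeta-c|^2\big).
\end{equation}
A Hermitian form is determined by its values on the vectors $Y_\zeta$. For $\zeta=0$ we have $gY_0=(p,\,\cosh2\omega z-2ap)^T$, so that $Y_0^*hY_0=4|p|^2(\fa(z)-a)$. This proves $(iii)$.

Along a curve, $S+A=\dot aX-\dot z\,e^{aX}H_0e^{-aX}$, and so $\dot gg^{-1}=\mathsf m(S+A)$. Differentiating $h$ twice, we get
\begin{equation}\label{eq:hdot}
\dot h=2g^*J\mathsf m(S)g,\qquad\ddot h=2g^*J\big(\mathsf m(\dot S+[S,A])+2\mathsf m(S)^2\big)g .
\end{equation}

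\smallskip
\noindent\textbf{Proof of $(i)$.} By \eqref{eq:form},
\[
Y_\zeta^*h'Y_\zeta\ge2(R'-|c'|)\big(1+|\zeta-c|^2/R^2\big).
\]
So $h'$ is positive-definite, and by \eqref{eq:hdot} so is $J\mathsf m(S)$. With $z'=\alpha+i\beta$,
\[
J\mathsf m(S)=\begin{pmatrix}-2\big(a'+\alpha(4a^2-\omega^2)\big)&-4ia\beta\\4ia\beta&2\alpha\end{pmatrix}.
\]
The positivity of the last entry and of the determinant gives \eqref{eq:mono}.

\smallskip
\noindent\textbf{Proof of $(ii)$.} Let $\delta=2|c'|^2-(R^2)''$ and $k=(\omega,1)^T(\omega,1)$, so that $Y_\zeta^*kY_\zeta=1$. By \eqref{eq:form}, $(Rh)''=-2\delta k$. Since the dot is $R^2\partial_s$,
\[
\ddot h=R^3(Rh)''-R^3R''h=-2\delta R^3k-R^3R''h .
\]
The matrix $\mathsf m(S)^2$ is a real multiple of the identity. Also $(\omega,1)g^{-1}=e^{-2\omega z}(\omega+2a,\,1)$. Hence \eqref{eq:hdot} gives, for some real $r$,
\[
J\mathsf m(\dot S+[S,A])=-\delta R^3e^{-4\omega\Re z}\begin{pmatrix}(\omega+2a)^2&\omega+2a\\\omega+2a&1\end{pmatrix}+rJ .
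\]
The operator $\dot S+[S,A]$ is symmetric, so the off-diagonal entries on the left are purely imaginary. Those on the right are real. Hence they vanish, and the diagonal entries give $(ii)$. \qed

\section{Solutions on a half-line}

The next lemma is a Hilbert space version of Levinson's theorem \cite{Le}. The operator $\cL=\frac14(-\Delta+|y|^2)$ has the eigenvalues $\lambda_m=m/2+d/4$. Let $Q_m$ be the spectral projection onto the eigenvalues up to $\lambda_m$, with $Q_{-1}=0$. Its range consists of the polynomials of degree at most $m$ times $e^{-|y|^2/2}$.

\begin{lemma}\label{lem:lev}
Let $\cL^{-1/2}\cB(\tau)$ be strongly continuous on $L^2$ for $\tau\le0$, with norm $O(e^{\tau/2})$. Let $\cF_\lambda$ be the space of mild solutions $w\in C((-\infty,0];L^2)$ of $\dot w=-\cL w+\cB w$ such that $\|w(\tau)\|=O(e^{-\lambda\tau})$.
\begin{itemize}
\item[$(i)$] If $\lambda<\lambda_0$, then $\cF_\lambda=\{0\}$. If $\lambda_m\le\lambda<\lambda_{m+1}$, then $\cF_\lambda=\cF_{\lambda_m}$, and for $\tau_0$ negative enough the map $w\mapsto Q_mw(\tau_0)$ is an isomorphism onto the range of $Q_m$.
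\item[$(ii)$] If $w\in\cF_{\lambda_m}$ belongs to no $\cF_\lambda$ with $\lambda<\lambda_m$, then $\|w(\tau)\|\asymp e^{-\lambda_m\tau}$ as $\tau\to-\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\|e^{-s\cL}\cL^{1/2}\|\lesssim s^{-1/2}$, mild solutions exist and are unique forward in time. So we may work on $(-\infty,\tau_0]$.

Let $Q=Q_m$ if $\lambda_m\le\lambda<\lambda_{m+1}$, and $Q=0$ if $\lambda<\lambda_0$. A continuous function with $\|w\|=O(e^{-\lambda\tau})$ is a mild solution if and only if
\begin{multline}\label{eq:fix}
w(\tau)=e^{(\tau_0-\tau)\cL}Qw(\tau_0)-\int_\tau^{\tau_0}e^{(\tau'-\tau)\cL}Q\cB w\,d\tau'\\
+\int_{-\infty}^\tau e^{(\tau'-\tau)\cL}(I-Q)\cB w\,d\tau' .
\end{multline}
For $s>0$ we have
\[
\|e^{s\cL}Q\cL^{1/2}\|\lesssim e^{\lambda s},\qquad\|e^{-s\cL}(I-Q)\cL^{1/2}\|\lesssim(1+s^{-1/2})e^{-\lambda s}.
\]
So the two integrals define an operator of norm $O(e^{\tau_0/2})$ for the norm $\sup_{\tau\le\tau_0}e^{\lambda\tau}\|w(\tau)\|$. For $\tau_0$ negative enough, \eqref{eq:fix} has exactly one solution for each value of $Qw(\tau_0)$. The dimension of $\cF_\lambda$ is thus constant for $\lambda_m\le\lambda<\lambda_{m+1}$. Since these spaces are nested, $(i)$ follows.

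For $(ii)$, let $y(\tau)=e^{\lambda_m\tau}(Q_m-Q_{m-1})w(\tau)$. Then $\dot y=O(e^{\tau/2})$, so $y$ has a limit at $-\infty$. If the limit is not zero, we are done. Otherwise $y=O(e^{\tau/2})$, so this component of $w$ is $O(e^{-\lambda\tau})$ with $\lambda=\lambda_m-1/4$. Since $\|\cL^{-1/2}\cB w\|=O(e^{(1/2-\lambda_m)\tau})$, formula \eqref{eq:fix} with $Q=Q_m$ gives the same bound for $Q_{m-1}w$ and $(I-Q_m)w$. Then $w\in\cF_\lambda$, contrary to the hypothesis.
\end{proof}

\end{document}
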